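\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\HH}{\mathbb H}
\newcommand{\LL}{\mathcal L}
\newcommand{\e}{\varepsilon}
\newcommand{\ii}{{\rm i}}
\newcommand{\la}{\lambda}
\newcommand{\s}{\sigma}
\newcommand{\vv}{\mathbf v}
\newcommand{\cc}{\mathbf c}
\newcommand{\jj}{\mathsf j}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fe}{\mathfrak e}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\nn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\title[Blow up of small solutions on generic tori]{Blow up of small smooth solutions and almost optimal lifespan for a quadratic Schr\"odinger equation on generic tori}
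\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Hamiltonian Schr\"odinger equation with positive mass and nonlinearity $u^2+2|u|^2$ on flat tori. In every sufficiently large dimension, for every mass and a Baire generic metric, every $C^\infty$ neighbourhood of the origin contains data whose solutions blow up in finite time. The singularity can appear almost as early as the local theory allows. Given $\mathtt a>0$, in dimension $d\ge d_0(\mathtt a)$ and for every $s$, there are data of arbitrarily small size $\epsilon$ in $H^s$ with lifespan at most $\epsilon^{-1-\mathtt a}$. In particular the lifespan $\epsilon^{-2}$, proved by Feola and Montalto for almost every mass, fails on a residual set of parameters.

A cascade of three wave resonances first creates finitely many high frequency plane waves. Their instabilities then amplify an exponentially small perturbation into localized travelling waves, whose collision produces the singularity.
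\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the equation
\begin{equation}\label{main}
\ii\partial_tu=\Lambda u+Q(u),\qquad Q(u):=u^2+2|u|^2,\qquad x\in\T^d=(\R/2\pi\Z)^d .
\end{equation}
Here $\Lambda=-\Delta_g+m$ is the Fourier multiplier with symbol $\Lambda(k)=G(k,k)+m$, the mass $m$ is positive, and the metric $G$ is a positive definite symmetric bilinear form. The equation has the Hamiltonian
\[
H(u)=\int_{\T^d}\bar u\,\Lambda u+|u|^2(u+\bar u)\,dx ,
\]
and belongs to the family studied by Feola and Montalto \cite{FM}. The quadratic part of $H$ is positive definite.

For $u_0\in H^s$, $s>d/2$, let $T_*(u_0)$ be the maximal forward time of existence. The local theory gives $T_*\gtrsim\|u_0\|_{H^s}^{-1}$. By \cite{FM}, for each $G$, almost every $m$ and large $s$, small data satisfy $T_*\gtrsim\|u_0\|_{H^s}^{-2}$. Such estimates do not say whether small smooth solutions ever cease to exist, nor whether the excluded parameters are a real obstruction. We prove the following.

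\begin{theorem}\label{thm}
For every $\mathtt a>0$ there is $d_0$ with the following property. For every $d\ge d_0$ and every $m>0$ there is a dense $G_\delta$ set $\mathcal G_m$ of metrics on $\T^d$ such that, for all $G\in\mathcal G_m$, $s>d/2$ and $\epsilon>0$, a nonempty open set of data $u_0\in H^s(\T^d)$ satisfies
\[
\|u_0\|_{H^s}<\epsilon,\qquad T_*(u_0)\le\|u_0\|_{H^s}^{-1-\mathtt a},\qquad
\limsup_{t\uparrow T_*}\|u(t)\|_{L^\infty}=\infty .
\]
\end{theorem}

Let us comment on this statement.

The dimension, the torus and the exponent do not depend on $s$. So blow up occurs arbitrarily close to the origin in $C^\infty$, for data which may be taken to be trigonometric polynomials. No amount of regularity restores a lifespan beyond $\epsilon^{-1-\mathtt a}$.

The set of pairs $(G,m)$ in the theorem is itself a dense $G_\delta$. By the Kuratowski--Ulam theorem, on a generic torus the conclusion of \cite{FM} fails for a residual set of masses, although it holds for almost every mass.

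The result has two limitations. The dimension $d_0$ is very large, and we do not estimate it. Genericity is meant in the sense of Baire: for $\mathtt a<1$ our pairs $(G,m)$ form a null set, by \cite{FM}. We do not decide whether small solutions can blow up, at a later time, for Lebesgue typical parameters.

\medskip\noindent{\bf Related literature.}

\smallskip\noindent\emph{Long time existence.}
Under non-resonance conditions, normal forms give lifespans $\epsilon^{-r}$ for every $r$, in spaces $H^s$ with $s\ge s(r)$. We refer to Bambusi--Gr\'ebert \cite{BG}, to Bambusi--Feola--Montalto \cite{BFM} for flat tori, and to Bambusi--Bernier--Gr\'ebert--Imekraz \cite{BBGI} for compact manifolds. Bernier--Camps \cite{BC} treat typical data on generic tori without a potential. A quadratic lifespan for three dimensional water waves is proved in \cite{FMM}.

\smallskip\noindent\emph{Growth of Sobolev norms.}
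For the cubic equation on $\T^2$, large finite growth was obtained by Colliander--Keel--Staffilani--Takaoka--Tao \cite{CKSTT}, and on irrational tori by Giuliani--Guardia \cite{GG}. Chen \cite{Chen} has recently constructed unbounded orbits, using a tree of orthogonal pairs of frequencies driven by a low frequency solution. All these solutions are global.

\smallskip\noindent\emph{Blow up.}
When $m=0$, small solutions of quadratic equations may blow up through the growth of their mean value. See G\'erard--Pierfelice \cite{GP} for Hamiltonian nonlinearities, and \cite{Oh,FG} for nonlinearities such as $|u|^2$. A positive mass removes this mechanism. For energy supercritical defocusing equations, singular solutions with large smooth data are constructed in \cite{MRRS} and, on $\T^{12}$, in \cite{OAI}. Scaling can make concentrated data small only below the critical regularity, which for \eqref{main} is $d/2-2$.

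\medskip\noindent{\bf Scheme of the proof and plan of the paper.}
Section \ref{s2} gives a criterion for blow up which is open in $(G,m,u_0)$, by the test function method \cite{MP,IW}. It then suffices to treat a dense family of metrics. These have prescribed resonances in a group of variables $x$ of fixed dimension, and are generic in many further variables $y\in\T^L$.

In Section \ref{s3} we construct a solution, independent of $y$, which follows a dyadic model of Katz--Pavlovi\'c type \cite{KP}. Assembling a cascade from quadratic gates is in the spirit of Tao \cite{Tao}. We adjust the coupling constants by large low modes, as with the dark states of quantum optics \cite{FL}. The cascade leaves behind finitely many plane waves, the \emph{pumps}, of frequency $\la$ and amplitude about $\la^{-P-8}$. The exponent $P$ depends neither on $s$ nor on $L$.

Each pump amplifies the modes in a thin spherical shell. A superposition of these modes is a wave of width $1/\la$ in $y$, which travels with the velocity of the pump. Section \ref{s4} constructs these waves and proves a dispersive estimate for the linearized flow. It uses the absence of refocusing on generic tori, as in \cite{DGG}.

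The waves grow slowly, so we cannot follow a single one up to a large amplitude. Instead we let $K\gg1$ small ones collide. Near the collision their sum is close to a large solution on $\R^L$, constructed in Section \ref{s5}, which meets the criterion. Section \ref{s6} controls the nonlinear error by comparing growth rates, as in \cite{Gre}. The arithmetic lemmata are proved in Appendix \ref{app}.

\section{Functional setting}\label{s2}

\subsection{A criterion for blow up}

\begin{definition}
The triple $(G,m,u_0)$ \emph{fails before $T_2$} if there are $T_1<T_2$ and $0\le\psi\in C_c^\infty((0,T_2)\times\T^d)$ such that the solution exists on $[0,T_1]$ and
\begin{equation}\label{crit}
\iint_{t\le T_1}|u|^2\psi^4>\iint\psi^{-4}\big(|\partial_t\psi^4|^2+|\Lambda\psi^4|^2\big).
\end{equation}
\end{definition}

The last integrand is a polynomial in $\psi$ and its derivatives. By continuous dependence, the condition is open in $(G,m,u_0)$, with $u_0\in H^s$ and $s>d/2$. It is preserved by lifting to a covering torus.

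\begin{lemma}\label{Lcrit}
If $(G,m,u_0)$ fails before $T_2$, then $T_*<T_2$ and $u$ is unbounded on $[0,T_*)$.
\end{lemma}
\begin{proof}
We have $-\partial_t\im u-\Lambda\re u=\re Q(u)\ge|u|^2$. If the solution existed on the support of $\psi$, then testing with $\psi^4$ and using the Cauchy--Schwarz inequality would contradict \eqref{crit}. Bounded solutions can be continued in $H^s$.
\end{proof}

The scaling $u\mapsto\mu u(\mu t,x)$ replaces $(G,m)$ by $(\mu G,\mu m)$. From now on $m=2$, so that
\[
\Lambda(k+k')-\Lambda(k)-\Lambda(k')=2\big(G(k,k')-1\big).
\]

\subsection{The lattice of frequencies}

In the quaternions $\HH$, with $\langle a,b\rangle=\re(a\bar b)$, let $\omega=e^{2\pi\mathbf i/3}$ and consider the ring $\mathcal O=\Z[\omega]+\Z[\omega]\mathbf j$. Let $\mathcal U$ be the group of order $12$ generated by $\omega$ and $\mathbf j$. Put $J_\nu=\mathbf j$ for even $\nu$, $J_\nu=\omega\mathbf j$ for odd $\nu$, and
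\[
\xi_0=1,\qquad \xi_{\nu+1}=\xi_\nu(1+J_\nu),\qquad \pi_\nu=(1+J_\nu)(1+J_{\nu+1}).
\]
Then $|\xi_\nu|^2=2^\nu$, $\xi_{\nu+2r}=\xi_\nu\pi_\nu^r$, and $\xi_{\nu+1}g=\xi_\nu g+\xi_\nu J_\nu g$ is an orthogonal sum.

One computes $|\pi_\nu|=2$, $\re\pi_\nu=3/2$ and $\langle\pi_\nu,J_\nu\rangle=1/2$. As $3/2$ is not an algebraic integer, the argument of $\pi_\nu$ is an irrational multiple of $\pi$. Hence
\begin{equation}\label{irr}
\pi_\nu^r\notin\R,\qquad \re(\pi_\nu^rJ_\nu)\ne0\qquad(r\ne0).
\end{equation}
Beukers and Schlickewei \cite{BS} proved that $x+y=1$ has at most $2^{8\varrho+8}$ solutions in a finitely generated subgroup of $(\mathbb C^*)^2$ of rank $\varrho$. For $\alpha\in\HH$ we can write $\re(\pi_\nu^r\alpha)=zz_0^r+\bar z\bar z_0^r$ with $z\in\mathbb C$ and $z_0=(3+\ii\sqrt7)/2$. Therefore
\begin{equation}\label{BS}
\#\{r\in\Z:\re(\pi_\nu^r\alpha)=1\}\le2^{24}.
\end{equation}
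By \eqref{BS}, and since $\pi_\nu$ is invertible modulo $3$, we can fix an even $q\ge4$ such that $\xi_{\nu+q}\equiv\xi_\nu$ modulo $3\mathcal O$ and
\begin{equation}\label{q}
\re(\pi_\nu^r\alpha)\ne1\qquad\text{if }0\ne2r\in q\Z,\quad\alpha\in\{1,1\pm J_\nu\}.
\end{equation}

The set $\Sigma$ of \emph{species} consists of the triples $(\nu,g,\iota)\in\Z/q\Z\times\mathcal U\times\{1,2\}$ and of twelve symbols $w_g$, $g\in\mathcal U$. Each species $\s$ has two \emph{parents} $\s',\s''$:
\[
(\nu+1,g,\iota):\ \ (\nu,g,\iota),\ (\nu,J_\nu g,\iota);\qquad\qquad w_g:\ \ (0,g,1),\ (0,g,2).
\]
Different species have different pairs of parents. The group $\mathcal T$ of \emph{tags} is the free abelian group on the species $\s$, a second copy $\hat\s$ of them, and one more symbol $\fe$. We set
\[
p_\s=\s'+\s'',\qquad \ell_\s=\hat\s-p_\s,\qquad \ell_\s^*=\hat\s-\s .
\]
For $\vv\in\R^2$ write $\vv^1=(\vv,0)$ and $\vv^2=(0,\vv)$ in $\R^4$. Let ${\rm cl}:\mathcal T\to(\mathcal O/3\mathcal O)^4$ be the homomorphism which sends $\fe$ to $0$, and sends both $\s$ and $\hat\s$ to $\xi_\nu g\,(1,1)^\iota$ if $\s=(\nu,g,\iota)$, and to $g\,(1,1,1,1)$ if $\s=w_g$. Define
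\[
\LL_0=\{(\ft,X)\in\mathcal T\times\mathcal O^4:X\equiv{\rm cl}(\ft)\bmod3\},\qquad\LL=\LL_0\times\Z^L .
\]
The rank $d_1$ of $\LL_0$ is an absolute constant. We work on the torus dual to $\LL$, of dimension $d=d_1+L$, with variables $(x,y)$. Elements of $\LL$ are written $\jj=(j,\eta)$.

\subsection{Active modes and metrics}

Let $\mu_1,\dots,\mu_K$ be distinct quotients of positive integers congruent to $1$ modulo $3$. Let $M$ be the product of all their numerators and denominators, and $\vv_i=M(\mu_i,1/\mu_i)$. These vectors are pairwise non-parallel and congruent to $(1,1)$ modulo $3$. There are countably many such choices.

The large parameter $n$ runs through a fixed sequence in $q\mathbb N$ along which $\xi_n/|\xi_n|\to1$. We put
\begin{gather*}
\la=M2^{n/2},\qquad\e=\la^{-P},\qquad\delta=\e^{1/4},\qquad\kappa=\la^{-7},\qquad T=\la^{14},\\
t_0=\la^{13}/\e,\qquad t_*=T/\e,\qquad R=\la^{C_1},\qquad N=\lceil\log_2R\rceil .
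\end{gather*}
Here $C_1$ is a large absolute constant, $P$ is any sufficiently large integer, and $L\ge50P^2$.

\smallskip\noindent{\bf Notation.} All statements are meant for $n$ large. The letters $C,c$, in particular in $\la^C$, denote absolute constants. Constants implied by $\lesssim$ may depend on $s,P,L$ and the parameters of the metric, but not on $n$, $K$ or the $\vv_i$. We write $\lesssim_K$, $C_K$, $c_K$ when dependence on everything but $n$ is allowed.

\smallskip
A \emph{cell} is a pair $(\s,X)\in\LL_0$ of one of the forms
\[
\big((\nu,g,\iota),\ \xi_\nu g\,\vv_i^\iota\big),\quad\nu\ge0;\qquad\qquad\big(w_g,\ \xi_ng\,(\vv_i^1+\vv_i^2)\big).
\]
The former are the \emph{cascade cells} of generation $\nu$, and the latter are the \emph{pumps}. The pumps of species $w_1$ are denoted by $k_1,\dots,k_K$. Except in generation $0$, a cell has two parent cells $(\s',X')$, $(\s'',X'')$ with the same $i$ and with $X=X'+X''$. They have generation $\nu-1$, or $n$ in the case of a pump.

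We call $(p_\s,X)$ the \emph{port} and $(\hat\s,X)$ the \emph{centre} of the cell. The frequencies $\ell_\s,\ell_\s^*\in\LL_0$ are the \emph{catalysts}. The \emph{triads} are the relations
\begin{equation}\label{triads}
\begin{gathered}
(\s',X')+(\s'',X'')=(p_\s,X),\\
(p_\s,X)+\ell_\s=(\hat\s,X),\qquad(\s,X)+\ell_\s^*=(\hat\s,X).
\end{gathered}
\end{equation}
The set $\mathcal A$ of \emph{active} modes consists of the pumps and the cells of generation at most $N$, their ports and centres, and the catalysts. Thus $\#\mathcal A\lesssim_K\log\la$, and $|k|\lesssim_KR^{1/2}$ on $\mathcal A$.

We now define the form $G=G_n$. On tags it is arbitrary, subject to
\begin{equation}\label{tagcond}
G(p_\s,\ell_\s)=G(\s,\ell_\s^*)=1,\qquad G(\s',\s'')=\begin{cases}1-\theta&\text{if }\s=w_g,\\1&\text{otherwise,}\end{cases}
\end{equation}
where $\theta\in\R$. On $\HH^4$ it is $G(X,X')=\re\sum_{a,b}X_ah_{ab}\overline{X_b'}$, where $h$ is an arbitrary quaternionic Hermitian matrix subject to
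\[
\re h_{13}=\re h_{24}=0,\qquad\re h_{23}=-\re h_{14}+\theta\la^{-2}.
\]
Generators of $\mathcal T$ are orthogonal to $\HH^4$, except that
\[
G(w_g,X)=\la^{-2}\varphi_g\big(\im(\overline{\xi_ng}\,X)\big)
\]
with arbitrary linear forms $\varphi_g$ on $(\im\HH)^4$. Finally, for $k=(\ft,X)$ and $\eta\in\Z^L$,
\[
G(\eta,\eta)=E(\eta):=\sum_l\gamma_l\eta_l^2,\qquad G(k,\eta)=\beta(k)F(\eta),\quad F(\eta):=\cc\cdot\eta,
\]
where $\beta$ is a linear form in $X$ alone.

The \emph{parameters} are the free entries on tags and of $h$, together with $\theta,\varphi_g,\beta,\gamma,\cc$. They are independent of $n$. The forms $G_n$ converge to a form $G_\infty$ independent of $K$, and we only consider parameters with $G_\infty>0$. The two summands of every triad satisfy $G(k,k')=1$. For the parents of a pump this follows from $2^nM^2\theta\la^{-2}=\theta$.

\begin{proposition}\label{Pmain}
For almost every choice of the parameters and every integer $s\ge d$ there are $\vv_1,\dots,\vv_K$ and, for $n$ large, a smooth $u_0$ such that $\|u_0\|_{H^s}\le\la^{C_1+1-P}$ and $(G_n,2,u_0)$ fails before $\la^{P+15}$.
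\end{proposition}

\subsection{Resonances}

A pair $(\jj,\jj')$ in $\LL$ is \emph{resonant} if $|G(\jj,\jj')-1|\le\delta$. The next four lemmata hold for almost every choice of the parameters and all choices of the $\vv_i$. They are proved in Appendix \ref{app}.

\begin{lemma}\label{Lres}
Let $k+k'=k''$ in $\LL_0$.

$(i)$ If two of these modes are active, then either they form a triad or $|G(k,k')-1|\ge\la^{-C}$.

$(ii)$ If $k''$ is active and $(k,k')$ is resonant, then $k''$ is a port or a centre. For given $k$ this happens for at most $C$ ports of cascade cells.

$(iii)$ If $\ell$ is a catalyst or a tag $w_g$, then $|G(\jj,\ell-\jj)-1|\gtrsim\langle\jj\rangle^2$ for all $\jj\in\LL$.
\end{lemma}

\begin{lemma}\label{Lgraph}
Join $\jj,\jj'\in\LL$ if they are resonant and their sum is a pump. Every component of this graph is a path with at most two edges. In particular its adjacency matrix has norm at most $\sqrt2$.
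\end{lemma}

The \emph{charge} of a frequency is the coefficient of $\fe$ in its tag. For $\jj=(\fe,\eta)$ set
\[
\mathsf d_i(\eta):=G(\jj,k_i-\jj)-1=\beta(k_i)F(\eta)-E(\eta)+G(\fe,w_1-\fe)-1 .
\]
We call $\eta$ \emph{good} for $k_i$ if the following two conditions hold.
\begin{itemize}
\item[(a)] No pair $(\jj',k)$ or $(\jj'-k,k)$ is resonant, for $\jj'\in\{\jj,k_i-\jj\}$ and $k$ a pump or a catalyst.
\item[(b)] If $\jj'=(j',\eta)$ has charge one, $k$ is a pump and $(\jj',k-\jj')$ is resonant, then $\jj'=\jj$ and $k=k_i$.
\end{itemize}

\begin{lemma}\label{Lgood}
All but at most $\la^L\e^{9/8}$ of the $\eta\neq0$ with $|\mathsf d_i(\eta)|\le\e$ are good for $k_i$.
\end{lemma}

The norms $\|\cdot\|_p$ of $L^p(\T^L)$ are taken with respect to the measure $\la^Ldy$. A \emph{box} is a cube of side $4\la$ in $\R^L$.

\begin{lemma}\label{Lweyl}
If $f$ has its spectrum in a box and $|r|\le\e^{-3}$, then
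\begin{equation}\label{disp}
\|e^{-\ii rE(D)}f\|_3\lesssim\mathsf k(r)\|f\|_{3/2},\qquad\mathsf k(r):=\langle\la^2r\rangle^{-L/6}+\la^{-L/12}.
\end{equation}
Moreover ${\rm dist}(r\cc,2\pi\Z^L)\gtrsim\min(|r|,\la^{-1/2})$ for $|r|\le\e^{-2}$.
\end{lemma}

Note that $\int_{|r|\le\e^{-3}}\mathsf k(r)\,dr\lesssim\la^{-2}$.

\subsection{Classes of functions and operators}

We use a variant of the modulation spaces in \cite{WH}. Let $\Pi_{\mathsf q}$, $\mathsf q\in\Z^L$, be the multipliers of a smooth partition of unity by translates, supported in $\la\mathsf q+[-\la,\la]^L$. For $f=\sum_{k\in\LL_0}f_k(y)e^{\ii k\cdot x}$ set
\[
\|f\|_{X_p}=\sum_{k,\mathsf q}\|\Pi_{\mathsf q}f_k\|_p .
\]
The inequalities of Bernstein and H\"older give, uniformly in $\la$,
\[
X_{3/2}\subset X_2\subset X_3\subset L^\infty,\qquad\|fg\|_{X_{3/2}}\lesssim\|f\|_{X_3}\|g\|_{X_3}.
\]
The multipliers $e^{\ii\alpha F(D)}$ are translations, hence isometries of $X_p$.

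For a multiplier $\mathsf m(\eta)$, let $\|\mathsf m\|_*$ be the supremum of $\langle|\mathsf m|(D)f,f\rangle$ over all $f$ with spectrum in some box and $\|f\|_{3/2}\le1$. For a matrix $\mathsf M=(\mathsf M_{ab}(\eta))$ of multipliers put
\[
\nn{\mathsf M}=\sup_b\sum_a\sup_\eta|\mathsf M_{ab}(\eta)|,\qquad\|\mathsf M\|_*=\sup_b\sum_a\|\mathsf M_{ab}\|_* .
\]
The first norm is submultiplicative. By the definitions and the Cauchy--Schwarz inequality,
\begin{equation}\label{ideal}
\|\mathsf M\|_{X_{3/2}\to X_3}\lesssim\|\mathsf M\|_*\lesssim\nn{\mathsf M},\qquad
\|\mathsf M_1\mathsf M\mathsf M_2\|_*\le\nn{\mathsf M_1}\,\|\mathsf M\|_*\,\nn{\mathsf M_2}.
\end{equation}

\begin{lemma}\label{LST}
Let $\mathsf d=E+\alpha F+\alpha'$ and $\Delta\ge\e^3$. Uniformly in $\alpha,\alpha'\in\R$,
\[
\|\mathbf 1_{|\mathsf d|\le\Delta}\|_*\lesssim\Delta\la^{-2},\qquad\|\min(1,\Delta/|\mathsf d|)\|_*\lesssim\Delta\la^{-2}\log\la .
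\]
\end{lemma}
\begin{proof}
This is the Stein--Tomas argument. Majorize the indicator by $f(\mathsf d/\Delta)$, where $\hat f$ is supported in $[-1,1]$, and apply \eqref{disp} under the Fourier integral. For the second bound, sum dyadically over $\Delta\le|\mathsf d|\le\la^2$ and use $\|1\|_*\lesssim1$ beyond.
\end{proof}

\section{The energy cascade}\label{s3}

\subsection{The dyadic model}

Consider, for $\nu\ge0$ and with $a_{-1}=0$, the system
\begin{equation}\label{KP}
2\dot a_\nu=a_{\nu-1}^2-2a_\nu a_{\nu+1}-\mathbf 1_{\nu=n}\,\kappa Wa_n,\qquad(1+\kappa^2)\dot W=\kappa a_n^2 .
\end{equation}
We take $a_0(0)=1$ and all other initial values zero. The quantity $\sum2^\nu a_\nu^2+2^{n-1}(1+\kappa^2)W^2$ is conserved and equal to $1$. So the solution is global, and it is nonnegative.

\begin{lemma}\label{LKP}
For $0\le\tau\le T$ one has $\sup_\nu a_\nu(\tau)\le C/(1+\tau)$. Moreover $c\kappa2^{-n/2}\le W(T)\le C\kappa2^{-n/2}$.
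\end{lemma}
\begin{proof}
We work on the largest initial subinterval of $[0,T]$ on which $\kappa W\le1/T$. The local energies $\mathcal E_j=\sum_\nu(3/4)^{|\nu-j|}a_\nu^2$ satisfy
\[
\dot{\mathcal E}_j\le-\tfrac23\sum_\nu(3/4)^{|\nu-j|}a_\nu^2a_{\nu+1}.
\]
Let $\mu^2=\sup_j\mathcal E_j(\tau_0)$ and suppose $\mu\ge1/T$. Then $a_\nu\le\mu$ at all later times. If $\mathcal E_j(\tau_0)\ge\mu^2/2$, some $\nu$ with $|\nu-j|\le C$ has $a_\nu(\tau_0)\ge c\mu$. On $[\tau_0,\tau_0+1/\mu]$ the equations give $a_\nu\ge c\mu$ and $a_{\nu+1}\ge c\mu^2(\tau-\tau_0)$, so $\mathcal E_j$ drops by $c\mu^2$. Thus $\mu$ decreases by a fixed factor in time $1/\mu$, and iteration gives the decay.

It follows that $W\le\kappa\int\min(2^{-n},C\tau^{-2})d\tau\le C\kappa2^{-n/2}$. Hence $\kappa W=o(1/T)$, and the interval is all of $[0,T]$. Finally $\sum_{\nu\le n}2^\nu a_\nu^2$ decreases from $1$ to $o(1)$, and its derivative is $-2^na_n^2(2a_{n+1}+\kappa W)\ge-C2^{n/2}a_n^2$. Therefore $\int_0^Ta_n^2\ge c2^{-n/2}$.
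\end{proof}

\subsection{The resonant system}

Insert
\[
U^r=\frac{\ii\e}2\sum_{k\in\mathcal A}b_k(\e t)e^{\ii k\cdot x-\ii t\Lambda(k)},\qquad b_k\in\R,
\]
into \eqref{main}, and keep only the triads contained in $\mathcal A$. A triad $k+k'=k''$ contributes $b_kb_{k'}$ to $\dot b_{k''}$, $-b_{k'}b_{k''}$ to $\dot b_k$, and $-b_kb_{k''}$ to $\dot b_{k'}$.

Denote by $A,B,Y$ the amplitudes of a cell of species $\s$, of its port and of its centre. Let $A',A''$ be those of its parents, and $R_\s,R_\s^*$ those of the catalysts. The system reads
\begin{equation}\label{ressys}
\begin{gathered}
\dot B=A'A''-R_\s Y,\qquad\dot Y=R_\s B+R_\s^*A,\\
\dot A=-R_\s^*Y-\sum_{\rm children}A_{\rm other\ parent}B_{\rm child},\qquad
\dot R_\s=-\sum BY,\qquad\dot R_\s^*=-\sum AY .
\end{gathered}
\end{equation}
Put $\kappa_\s=\kappa$ for $\s=w_g$, and $\kappa_\s=1$ otherwise. Define $b^{\rm app}$ by taking $A=a_\nu$ in generation $\nu$, $A=W$ on the pumps, and
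\[
R_\s=R,\qquad R_\s^*=-\kappa_\s R,\qquad B=\kappa_\s A,\qquad Y=(A'A''-\kappa_\s\dot A)/R .
\]

\begin{lemma}\label{Lsys}
The solution $b$ of \eqref{ressys} with $b(0)=b^{\rm app}(0)$ satisfies $|b-b^{\rm app}|\le R^{-1/2}$ on $[0,T]$. Its amplitudes in generation $N$ are at most $\e$.
\end{lemma}
\begin{proof}
For $b^{\rm app}$ the equation for $B$ is exact. The equation for $A$ is \eqref{KP}, up to a missing term $O(2^{-N})$ in generation $N$. So the total residual is at most $\la/R$.

Let $e=b-b^{\rm app}$. A triad contributes $-2b^{\rm app}_{k''}e_ke_{k'}-e_ke_{k'}e_{k''}$ to $\frac12\frac d{d\tau}|e|^2$. Here $k''$ is a port or a centre, so the large amplitudes $R$ do not appear. Ports have size at most $C/(1+\tau)$, each cell has at most three children, and centres have size $O(1/R)$. Hence
\[
\tfrac d{d\tau}|e|\le\big(C(1+\tau)^{-1}+\la/R+\la|e|\big)|e|+\la/R .
\]
This gives $|e|\le\la^C/R$ with $C$ independent of $C_1$. The first claim follows if $C_1$ is large.

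Let $m_\nu$ be the maximum of $|(A,B,Y)|$ over generation $\nu$ and over $[0,T]$. The catalysts act skew-symmetrically on $(A,B,Y)$, so $m_\nu\le T(m_{\nu-1}^2+2m_\nu m_{\nu+1})$ for $\nu>n$. For $\nu\ge N/2$ we know that $m_\nu\le CR^{-1/4}\le1/(4T)$. Thus $2Tm_\nu\le(2Tm_{\nu-1})^2$ in this range, and $m_N$ is smaller than any power of $1/\la$.
\end{proof}

\subsection{Energy estimates}

Let $\Xi=R^2$, $\|z\|_\Xi=\|\langle D/\Xi\rangle^sz\|_{L^2}$, and $Q'(U)z=2(U+\bar U)z+2U\bar z$. One has $\|fg\|_\Xi\lesssim\Xi^{d/2}\|f\|_\Xi\|g\|_\Xi$. If one factor is independent of $y$, then $d$ can be replaced by $d_1$.

\begin{lemma}\label{Len}
Let $\ii\partial_tz=\Lambda z+Q'(U^r)z+f$ on a subinterval of $[0,t_*]$. There is a function $\mathsf N(t)$ between $\frac12\|z\|_\Xi$ and $2\|z\|_\Xi$ such that
\[
|\dot{\mathsf N}|\le2\e\,\mathfrak p(\e t)\mathsf N+2\|f\|_\Xi .
\]
In general one can take $\mathfrak p=T^{-1}+\sum|b_k|$, where the sum omits the catalysts. If $z$ is independent of $y$, one can take $\mathfrak p(\tau)=C/(1+\tau)$.
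\end{lemma}
\begin{proof}
Commuting $\langle D/\Xi\rangle^s$ with $U^r$ costs $\lesssim\e\Xi^{-1}\sum|k||b_k|=o(\e/T)$, so it suffices to argue in $L^2$. The real potential $U^r+\overline{U^r}$ does not contribute. Apart from $f$,
\[
\frac12\frac d{dt}\sum|z_\jj|^2=\e\re\sum_{\jj+\jj'=k\in\mathcal A}b_ke^{-\ii t\Lambda(k)}\bar z_\jj\bar z_{\jj'} .
\]
We integrate the non-resonant terms by parts in time. This changes the squared norm by a quadratic form of size $\e\la^C/\delta=o(1)$, and leaves a form of size $\e^2\la^C/\delta=o(\e/T)$.

By Lemma \ref{Lres}$(iii)$, no catalyst occurs in the resonant terms. This proves the general bound. If $z$ is independent of $y$, Lemma \ref{Lres}$(ii)$ and Schur's test bound the contribution of the cascade ports by $C/(1+\tau)$. The centres and the ports of the pumps have total amplitude $o(1/T)$.
\end{proof}

Set $\Gamma=\e W(T)$, so that $\Gamma\sim_K\e\la^{-8}$. Let $U_c$ be the part of $U^r$ carried by the catalysts, with their amplitudes frozen at time $0$. Let $U_p$ be the part carried by the pumps, with amplitudes replaced by $W(T)$.

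\begin{proposition}\label{Pback}
The solution $U$ of \eqref{main} with $U(0)=U^r(0)$ exists on $[0,t_*]$, and
\[
\|U(0)\|_{H^s}\lesssim_K\e R,\qquad\|U-U^r\|_\Xi\le\e^2\la^C .
\]
On $[t_0,t_*]$ the Fourier coefficients of $U-U_c-U_p$ have $\ell^1$ norm at most $\la^{-4}\Gamma$.
\end{proposition}
\begin{proof}
At time $0$ only the catalysts and the generations $0$ and $1$ are present. This gives the first bound.

By Lemmata \ref{Lres}$(i)$ and \ref{Lsys}, the residual of $U^r$ is, up to $O(\e^3)$, a sum of terms $O(\e^2\la^C)e^{\ii k\cdot x-\ii t(\Lambda(k)+\Omega)}$ with $|\Omega|\ge\la^{-C}$. Their coefficients have time derivative $O(\e^3\la^C)$. Dividing by $\Omega$ we obtain a corrector $U'=O(\e^2\la^C)$ such that $U^r+U'$ has residual $O(\e^3\la^C)$.

Then $z=U-U^r-U'$ satisfies the equation of Lemma \ref{Len}, with
\[
\|f\|_\Xi\le\la^C\big(\e^3+\e^2\|z\|_\Xi+\|z\|_\Xi^2\big).
\]
Since $z$ is independent of $y$, the Gronwall factor is $T^C$. For $P$ large, a continuity argument gives $\|z\|_\Xi\le\e^2\la^C$.

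For $\tau\ge\la^{13}$ the cascade has total amplitude $\lesssim_K\la^{-13}\log\la$, and $W(T)-W(\tau)\le\la^{-13}$. The ports of the pumps have size $\kappa W+O(R^{-1/2})$. The last claim follows.
\end{proof}

\section{The linearized equation}\label{s4}

In this section $t_0\le t'\le t\le t_*$, and we study
\begin{equation}\label{lin}
\ii\partial_tz=\Lambda z+Q'(U)z .
\end{equation}
Put $Z_{(k,+)}=z_k(y)$ and $Z_{(k,-)}=\overline{z_k(y)}$ for $k\in\LL_0$. The equation becomes $\ii\partial_tZ=(\mathsf L+\mathsf V[U])Z$, with $\mathsf L$ diagonal. It decouples over the frequencies $\eta$, which we call fibres.

A mode $k$ of $U$ produces entries of two kinds. \emph{Conversions} link $\jj$ and $\jj+k$, preserve the sign $\pm$, and form a Hermitian matrix. \emph{Pair entries} link $\jj$ and $k-\jj$, and reverse the sign. An entry is resonant if $(\jj,k)$, respectively $(\jj,k-\jj)$, is resonant.

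\subsection{Normal form and the catalysts}

Let $\mathsf V'$ be a collection of non-resonant entries of $\mathsf V[U_c+U_p]$. Dividing each by its divisor $\pm2(G-1)$, we obtain $\mathsf S$ with $\ii\dot{\mathsf S}+[\mathsf S,\mathsf L]=\mathsf V'$, of norm at most $\e\la^C/\delta$. The substitution $Z\mapsto(1+\mathsf S)Z$ changes the generator into
\begin{equation}\label{NF}
\mathsf L+(1+\mathsf S)^{-1}(\mathsf V-\mathsf V'+\mathsf V\mathsf S)=\mathsf L+\mathsf V-\mathsf V'+O(\e^{5/3}).
\end{equation}
These bounds hold for $\nn\cdot$, and on $\ell^2$ in each fibre.

First let $\mathsf V'$ consist of all the non-resonant entries of $\mathsf V[U_c]$. Then the bounds hold on $X_p$ as well. Indeed the divisors of the conversions do not depend on $\eta$. By Lemma \ref{Lres}$(iii)$ all pair entries are non-resonant, and their inverse divisors are symbols of order $-2$, hence Fourier transforms of integrable functions. By Proposition \ref{Pback} the new generator is
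\begin{equation}\label{gen}
\mathsf L+\mathsf C+\mathsf V[U_p]+\mathsf R,\qquad\nn{\mathsf R}+\|\mathsf R\|_{X_3\to X_3}\le\la^{-3}\Gamma,
\end{equation}
where $\mathsf C$ consists of the resonant conversions by catalysts.

\begin{lemma}\label{Lcat}
The flow $\mathsf U_0(t)$ of $\mathsf L+\mathsf C$ is unitary in each fibre. It only links indices with the same sign which differ by a bounded tag. Each entry in the column $(k,\pm)$ is a sum of boundedly many terms $a\,e^{\mp\ii t(E\pm2\beta(k)F+\alpha')}$, where $|a|\le1$ and $a,\alpha'$ are independent of $t$ and $\eta$.
\end{lemma}
\begin{proof}
We first show that the blocks of $\mathsf C$ have bounded size; this is a simple case of a lemma of Bourgain \cite{Bou}. Project a path without repetitions orthogonally onto $\mathcal T\otimes\R$. We get distinct points $x_l$ whose steps are $\pm$ catalysts and satisfy $|G(x_l,x_{l+1}-x_l)|\lesssim1$. We bound the length by induction on the number of catalysts used. By the inductive hypothesis, every long enough stretch of the path uses all of them. Hence $|G(x_l,\ell)|\lesssim1$ for all $l$ and all catalysts $\ell$ used. So the lattice vectors $x_l-x_0$, which lie in their span, are bounded.

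By \eqref{tagcond}, $\Lambda$ agrees on the catalysts with a linear form. This form takes the value $\Lambda$ on the generators of $\mathcal T$, except for the value $\Lambda+2\theta$ on $w_g$ and $\hat w_g$. So $\mathsf C$ is independent of time in a uniformly moving frame, and we diagonalize each Hermitian block there.
\end{proof}

\subsection{A dispersive estimate}

Let $\mathsf U(t,t')$ be the flow of $\mathsf L+\mathsf C+\mathsf V[U_p]$, and $\mathsf U_c(t,t')$ the flow obtained by deleting the pair entries. Write $\mathsf E$ for the diagonal matrix $\pm E$, and $\rho=\Gamma(t-t')$.

\begin{lemma}\label{Lflow}
One has
\[
\nn{\mathsf U}\lesssim_Ke^{1.45\rho},\qquad\nn{\mathsf U_c}\lesssim_Ke^{0.03\rho},\qquad
\|\mathsf U-\mathsf U_c\|_*\lesssim_K\Gamma\la^{-2}\log\la\;e^{1.45\rho},
\]
and $\|e^{\ii(t-t')\mathsf E}\mathsf U_c\|_{X_3\to X_3}\le\e^{-2}e^{0.04\rho}$.
\end{lemma}
\begin{proof}
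By Lemma \ref{Lcat} we may conjugate by $\mathsf U_0$. The generator becomes $\mathsf W=\mathsf W_c+\mathsf W_p$. The entries of $\mathsf W_c$ are sums of terms $ae^{\ii t(\alpha F+\alpha')}$ with $|\alpha|\lesssim_K\la$. Those of $\mathsf W_p$ are sums of terms $ae^{\pm2\ii t(E+\alpha F+\alpha')}$. In each column $\sum|a|\lesssim_K\Gamma$.

In each fibre $\mathsf U_c$ is unitary. Removing the non-resonant pump entries as in \eqref{NF}, and using Lemma \ref{Lgraph}, we find $\|\mathsf U\|_{\ell^2\to\ell^2}\le2e^{1.42\rho}$. Now expand the flow of $\mathsf W$ in its Dyson series. The terms of order larger than $C_K(1+\rho)$ have total norm $\nn\cdot\le1$. The other terms occupy, in each column, a set of $\lesssim_K(1+\rho)^{C_K}$ rows which is independent of $\eta$. On these rows we use the $\ell^2$ bound. This proves the first two estimates.

Let $\mathsf B(t)=\int_{t'}^t\mathsf W_p$. Lemma \ref{LST}, with $\Delta=1/(t-t')$, gives $\|\mathsf B\|_*\lesssim_K\Gamma\la^{-2}\log\la$. For the conjugated flows, Duhamel's formula and an integration by parts give
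\[
\mathsf U-\mathsf U_c=-\ii\mathsf B(t)\mathsf U_c-\int_{t'}^t\mathsf U(t,r)(\mathsf W\mathsf B-\mathsf B\mathsf W_c)(r)\,\mathsf U_c(r,t')\,dr .
\]
The third estimate follows from \eqref{ideal}.

The flow of $\mathsf W_c$ depends on $\eta$ only through $F$. It is unitary for every real $F$, so the second estimate holds with the supremum taken over $F\in\R$. By Duhamel's formula, its derivative in $F$ has norm $\lesssim_Kt_*\la\rho\,e^{0.03\rho}$. On a box, $F$ ranges over an interval of length $\lesssim\la$. On such an interval a function $\mathsf m(F)$ is a sum of exponentials of total mass $\lesssim\|\mathsf m\|_\infty+\la\|\mathsf m'\|_\infty$. These exponentials are translations, which gives the last estimate.
\end{proof}

\begin{proposition}\label{Pdisp}
The flow of \eqref{lin} from $t'$ to $t$ maps $X_{3/2}$ to $X_3$ with norm
\[
\lesssim\mathsf k(t-t')+C_K\Gamma\la^{-2}\log\la\;e^{1.5\rho}.
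\]
If $\rho\le c_K$, the factor $\log\la$ can be omitted.
\end{proposition}
\begin{proof}
It suffices to treat the generator \eqref{gen}. Sign-preserving matrices commute with $\mathsf E$, and sign-reversing matrices anticommute with it.

Suppose $\rho\le c_K$. Expand around $\mathsf U_0$ in powers of $\mathsf V[U_p]+\mathsf R$, and split each factor into its sign-preserving and sign-reversing parts. An integrand of order $l$, with times $t'\le r_1\le\dots\le r_l\le t$, equals $\mathsf Me^{-\ii r\mathsf E}$, where $\|\mathsf M\|_{X_3\to X_3}\lesssim(C_K\Gamma)^l$ and
\begin{equation}\label{r}
r=(r_1-t')\pm(r_2-r_1)\pm\dots\pm(t-r_l).
\end{equation}
The sign changes at each reversing factor. If there is none, then $r=t-t'$, and by \eqref{disp} these terms sum to $\lesssim\mathsf k(t-t')$. If the factor at time $r_j$ reverses the sign, then $\partial r/\partial r_j=\pm2$, so $\int\mathsf k(r)dr_j\lesssim\la^{-2}$. These terms sum to $\lesssim_K\Gamma\la^{-2}$.

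Suppose $\rho\ge c_K$, so that $t-t'\ge1$. Expand around $\mathsf U$ in powers of $\mathsf R$. The terms of order at least $2P$ have total norm $\nn\cdot\lesssim_K\e^2e^{1.5\rho}$, which is acceptable. In the other terms write each $\mathsf U$ as $\mathsf U_c+(\mathsf U-\mathsf U_c)$. The terms containing a difference are acceptable by Lemma \ref{Lflow} and \eqref{ideal}.

The remaining integrands again have the form $\mathsf Me^{-\ii r\mathsf E}$, with $r$ as in \eqref{r}. By \eqref{disp} and Lemma \ref{Lflow}, the region $|r|\ge1$ contributes $\lesssim\e^{-4P}\la^{-L/12}e^{1.5\rho}$. This is acceptable since $L\ge50P^2$ and $P$ is large. In the region $|r|<1$ there is a reversing factor, whose time is confined to an interval of length one. There the norm $\nn\cdot$ gives the bound $\lesssim_K\la^{-3}\Gamma e^{1.5\rho}$.
\end{proof}

\subsection{The amplified waves}

From now on $\rho=\Gamma(t-t_*)\le0$ and $\vartheta=\fe\cdot x$. Fix $\phi\in C_c^\infty(\R^L\setminus\{0\})$ and put
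\[
f_\phi=\la^{-L}\sum_\eta\phi(\eta/\la)e^{\ii\eta\cdot y},\qquad
\Phi_i=\frac1{2\pi}\int_{|r|\le\la}e^{\ii r\mathsf d_i(D)/\la^2}f_\phi\,dr .
\]
We have $\|f_\phi\|_{X_{3/2}}\lesssim1$. So the integrand has norm $\lesssim\mathsf k(r/\la^2)$ in $X_3$, and $\|\Phi_i\|_{X_3}\lesssim1$.

\begin{proposition}\label{Pwave}
Let $\varpi$ be supported in $[0.92,0.96]$ with $\|\varpi\|_{C^3}\le\la^{1/2}$, and let $\mathsf h(\rho)=\int\varpi(r)e^{r\rho}dr$. For each $i\le K$ there is a solution $v_i$ of \eqref{lin} on $[t_0,t_*]$ such that
\[
\big\|v_i(t)-\mathsf h(\rho)\,e^{\ii\vartheta-\ii\omega_0(t-t_*)}\,\Phi_i\big(y-(t-t_*)\beta(k_i)\cc\big)\big\|_{X_3}\le\la^{-1}e^{0.8\rho},
\]
where $\omega_0=G(\fe,w_1)+1$. Moreover $v_i(t_0)$ has only frequencies $\lesssim_K\la$.
\end{proposition}
\begin{proof}
{\sc The two mode system.} Let $\jj=(\fe,\eta)$, $\jj'=k_i-\jj$ and $\varsigma=\mathsf d_i(\eta)/\Gamma$. Keep only the coupling of these two modes by the pump $k_i$, and put
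\[
z_\jj=e^{-\ii t(\Lambda(\jj)+\mathsf d_i)}\mathsf p,\qquad\bar z_{\jj'}=e^{\ii t(\Lambda(\jj')+\mathsf d_i)}\mathsf q .
\]
Then $\partial_\rho\mathsf p=\ii\varsigma\mathsf p+\mathsf q$ and $\partial_\rho\mathsf q=-\ii\varsigma\mathsf q+\mathsf p$. With $r=\sqrt{1-\varsigma^2}$ we take the growing solution
\[
\mathsf q=\frac{{\rm sgn}\,\varsigma}{2\ii r}\varpi(r)e^{r\rho},\qquad\mathsf p=(r+\ii\varsigma)\mathsf q,
\]
extended by zero to $|\varsigma|\ge1$. It satisfies
\begin{equation}\label{means}
\int\mathsf p\,d\varsigma=\mathsf h(\rho),\qquad\int\mathsf q\,d\varsigma=0 .
\end{equation}
Multiply $(\mathsf p,\mathsf q)$ by $\la^{2-L}\Gamma^{-1}\phi(\eta/\la)e^{\ii t_*(\Lambda(\jj)+\mathsf d_i)}$, sum over $\eta$, and call the result $v_i^0$. The phases only produce translations, because $\Lambda(\jj)+\mathsf d_i=\beta(k_i)F+\omega_0$, and $\Lambda(\jj')+\mathsf d_i$ is $\Lambda(k_i)$ minus this quantity.

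Taking the Fourier transform in $\varsigma$, we have
\[
\frac{\la^2}\Gamma\mathsf p\Big(\rho,\frac{\mathsf d_i}\Gamma\Big)=\frac1{2\pi}\int\hat{\mathsf p}\Big(\rho,\frac{\Gamma r}{\la^2}\Big)e^{\ii r\mathsf d_i/\la^2}dr .
\]
The functions $\langle r\rangle^2\hat{\mathsf p}(\rho,r)$ and $\partial_r\hat{\mathsf p}(\rho,r)$ are $\lesssim\la^{1/2}e^{0.9\rho}$. For $|r|\le\la$ we replace $\hat{\mathsf p}$ by its value at $0$. For $\la\le|r|\le\la^2\e^{-3}$ we use \eqref{disp}, and beyond that the decay of $\hat{\mathsf p}$. The same applies to $\mathsf q$. By \eqref{means}, $v_i^0$ satisfies the required estimate, with error $\e^{1/2}e^{0.9\rho}$.

\smallskip
{\sc Correction to an exact solution.} Let $S$ be the set of $\eta\in\la\,{\rm supp}\,\phi$ with $|\mathsf d_i|\le\Gamma$. Lemma \ref{LST} gives $\#S\lesssim\la^{L-2}\Gamma$, and $\|f\|_{X_3}\lesssim\Gamma^{1/2}\la^{-1}\|f\|_2$ for $f(y)$ with spectrum in $S$. Hence, for $S'\subset S$,
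\begin{equation}\label{shell}
\Big\|\la^{2-L}\Gamma^{-1}\sum_{\eta\in S'}a_\eta e^{\ii\eta\cdot y}\Big\|_{X_3}\lesssim\Big(\frac{\#S'}{\la^{L-2}\Gamma}\Big)^{1/2}\sup|a_\eta|\lesssim\sup|a_\eta| .
\end{equation}
By Lemma \ref{Lgood} we may therefore discard the fibres which are not good.

On the good fibres in the support of $v_i^0$, restrict to the indices $(k,\pm)$ of charge $\pm1$. This set is invariant. Apply \eqref{NF} to all the non-resonant entries of $\mathsf V[U_c+U_p]$. By (a) and (b), the new generator is the direct sum of the two mode system and of a Hermitian system, up to a remainder with $\nn\cdot\le\la^{-3}\Gamma$. The flow of the Hermitian system grows at rate at most $0.03\,\Gamma$ in $\nn\cdot$, as in Lemma \ref{Lflow}. The two mode system has rates $\pm r\Gamma$ with $r\ge0.92$, and bounded spectral projections.

We solve the inhomogeneous equation by integrating the growing direction backward from $t_*$, and everything else forward from $t_0$. For the norm $\sup_te^{-0.8\rho}\sum_a\sup_\eta|Z_a|$ this solution operator has norm $\lesssim_K1/\Gamma$. A Neumann series then gives an exact solution, with a correction of size $\lesssim_K\la^{-5/2}\la^{2-L}\Gamma^{-1}$. We conclude by \eqref{shell}. At time $t_0$ only the modes $\jj,\jj'$ and their images under $\mathsf S$ are present. Since the charges $1$ and $-1$ refer to disjoint sets of frequencies, the $Z$ so obtained comes from a solution of \eqref{lin}.
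\end{proof}

\section{A large solution on Euclidean space}\label{s5}

Here $y\in\R^L$, and $\vartheta\in\T$ is a parameter. Norms and integrals refer to both variables.

\begin{proposition}\label{Peucl}
Let $\Omega\subset\R^L\setminus\{0\}$ be open and nonempty. There are $\phi_0\in C_c^\infty(\Omega)$, $r_*\geq1$ and a solution $u_\infty=v_\infty+z_\infty$ of $\ii\partial_tu=E(D)u+Q(u)$ on $t\le-r_*$ such that
\[
v_\infty=e^{\ii\vartheta}\int\phi_0(\zeta)e^{\ii\zeta\cdot y-\ii tE(\zeta)}d\zeta,\qquad\|z_\infty(t)\|_{H^{L+3}}\lesssim|t|^{-3}.
\]
Moreover \eqref{crit} holds for $u_\infty$ with $T_1=-r_*$, with $E(D)$ in place of $\Lambda$, and with some $0\le\psi\in C_c^\infty(\R\times\R^L)$.
\end{proposition}
\begin{proof}
We may assume $E(D)=-\Delta$. For $a\geq L/2$, let $\mathcal S^a$ be the class of functions on $t\le-1$ which, for every $l$, are equal to a finite sum of terms $e^{\ii j|y|^2/4t}b(t,y,\vartheta)$, $j\in\Z$, up to $O(|t|^{-l})$ in $H^l$. We require $b$ to be smooth on $\{t\le0,\ y\ne0\}$, homogeneous in $(t,y)$ of degree at most $-a$, and zero for small $|y/t|$. If $j\neq0$, it must also vanish for large $|y/t|$.

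These classes are stable under conjugation, and $\mathcal S^a\mathcal S^{a'}\subset\mathcal S^{a+a'}$. For $a>L/2+1$ the Duhamel integral from $-\infty$ maps $\mathcal S^a$ to $\mathcal S^{a-1}$. Indeed $\ii\partial_t+\Delta$ acts on $b$ as
\[
(j-j^2)\frac{|y|^2}{4t^2}+\ii\Big(\partial_t+j\frac yt\cdot\nabla+\frac{jL}{2t}\Big)+\Delta .
\]
For $j\ne0,1$ we divide by the first term. For $j=1$ the second term acts on functions of degree $1-a$ as multiplication by $\ii(1-a+L/2)/t\ne0$. For $j=0$ we integrate in $t$ from $-\infty$. In each case the error has degree lower by at least one, so we can iterate. The final remainder is integrated in $H^l$.

Take $\phi_0=A\phi_1$ with a fixed $\phi_1\ne0$ and $A=r_*^{L/2-5/4}$. Let $\sum A^lu_l$ be the Picard series from $t=-\infty$. Stationary phase gives $u_1\in\mathcal S^{L/2}$, hence $u_l\in\mathcal S^{1+l(L/2-1)}$. For $t\le-r_*$ we have $\varrho(t):=A|t|^{1-L/2}\le|t|^{-1/4}$. Uniformly in $r_*$,
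\[
\|A^lu_l\|_{W^{L+3,\infty}}\lesssim_l|t|^{-1}\varrho^l,\qquad\|A^lu_l\|_{H^{L+3}}\lesssim_lA\varrho^{l-1}.
\]
The sum over $l\le2L+8$ is thus $O(|t|^{-5/4})$ in $W^{L+3,\infty}$, and its residual is $O(|t|^{-4})$ in $H^{L+3}$. For $r_*$ large, a contraction argument gives an exact solution at distance $O(|t|^{-3})$ in $H^{L+3}$. So $\|z_\infty\|_{H^{L+3}}\lesssim A\varrho+|t|^{-3}$.

Let $\psi=\psi_0(t/r_*^2,y/r_*)$, with $\psi_0=1$ on a large fixed ball. The right side of \eqref{crit} is $\lesssim r_*^{L-2}$. For $r_*\le|t|\le2r_*$, most of the mass of $v_\infty$ lies where $\psi=1$, while $\|z_\infty\|_{L^2}=o(A)$. So the left side is $\gtrsim r_*A^2=r_*^{L-3/2}$. It remains to fix $r_*$ large.
\end{proof}

\section{The collision and proof of Theorem \ref{thm} concluded}\label{s6}

The function $b(\mu)=\beta(\mu,1/\mu,\mu,1/\mu)$ is not constant on $\mu>0$ for almost every $\beta$. Fix a compact interval $I\not\ni0$ in its range. Apply Proposition \ref{Peucl} with
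\[
\Omega=\{\zeta:E(\zeta)/F(\zeta)\in{\rm int}\,I\},\qquad\text{and set }\ \phi=|F|\phi_0 .
\]
These objects do not depend on $K$. Given $K$, divide $I$ into $K$ equal parts, and choose $\mu_i$ so that $b_i=b(\mu_i)$ lies in the middle third of the $i$-th part. Then $\beta(k_i)/\la\to b_i$ as $n\to\infty$.

\subsection{The linear wave}

To absorb the logarithm in Proposition \ref{Pdisp}, we need a wave which stays small for a long time and then rises in a time $o(1/\Gamma)$. Let $\rho_1=(\log\la)^{-1/4}$ and $l=\lfloor(\log\la)^{1/2}\rfloor$, and let $\mathsf T_l$ be the Chebyshev polynomial of degree $l$. Fix a smooth probability density $\varpi_0$ supported in $[0.92,0.95]$, and put
\[
\mathsf h(\rho)=\frac{\mathsf T_l(2e^{(\rho+\rho_1)/100l}-1)}{\mathsf T_l(2e^{\rho_1/100l}-1)}\int\varpi_0(r)e^{r\rho}dr .
\]
The coefficients of $\mathsf T_l$ are at most $C^l$, so $\mathsf h$ is admissible in Proposition \ref{Pwave}. The denominator is at least $\frac12\exp(c\sqrt{l\rho_1})$. Consequently $\mathsf h(0)=1$, $|\mathsf h|\le1$ on $\rho\le0$, and
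\begin{equation}\label{cheb}
|\mathsf h(\rho)|\le(\log\la)^{-2}e^{0.8\rho}\qquad\text{for }\rho\le-\rho_1 .
\end{equation}
We define $v_{\rm lin}=|I|K^{-1}\sum_iv_i$.

We use the variables $\mathsf t=\la^2(t-t_*)$ and $\mathsf y=\la y$. Let $\chi(\mathsf t,\mathsf y)$ be the dilation by a large factor $r_2$ of a fixed cut-off equal to one near the origin. We regard $\tilde v=\chi v_\infty$ and $\tilde z=\chi z_\infty$ as functions on the torus. In the variables $(\vartheta,\mathsf y)$ the norm of $W^{L+2,p}$ controls that of $X_p$. So, uniformly in $r_2$,
\begin{equation}\label{dec}
\|\tilde v\|_{X_3}+\|\tilde z\|_{X_3}\lesssim|\mathsf t|^{-2}\qquad(\mathsf t\le-r_*).
\end{equation}

\begin{lemma}\label{Lcoll}
Let $\epsilon_0>0$. If $r_2$ and $K$, and then $n$, are large enough, then $\|v_{\rm lin}-\tilde v\|_{X_3}\le\epsilon_0$ on $[t_0,t_*]$.
\end{lemma}
\begin{proof}
Insert a smooth cut-off $\chi_0(r/r_0)$, equal to one near $0$, in the definition of $\Phi_i$. This costs $O(1/r_0)+o(1)$ in $X_3$. By Poisson's formula, the truncated $\Phi_i$ is the periodization of a function of $\mathsf y$ which converges in the Schwartz space, as $n\to\infty$, to $\Psi_{b_i}$. Here
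\[
\Psi_b(\mathsf y)=\frac1{2\pi}\iint\chi_0(r/r_0)\,e^{\ii r(bF(\zeta)-E(\zeta))+\ii\zeta\cdot\mathsf y}\phi(\zeta)\,d\zeta\,dr .
\]
Since $\int_I\delta_0(bF-E)e^{-\ii\mathsf tbF}db=e^{-\ii\mathsf tE}/|F|$ on $\Omega$, we have
\[
\int_I\Psi_b(\mathsf y-\mathsf tb\,\cc)\,db\longrightarrow e^{-\ii\vartheta}v_\infty(\mathsf t,\mathsf y)\qquad(r_0\to\infty).
\]
By the Euclidean dispersive estimate, the error is $O(1/r_0)$ in $W^{L+2,3}$, uniformly in $\mathsf t$. Fix $r_0$ so that all these errors are much smaller than $\epsilon_0$.

By Lemma \ref{Lweyl}, the centres of the $i$-th and the $i'$-th wave are at distance $\gtrsim\min(|\mathsf t||i-i'|/K,\la^{1/2})$ in the variable $\mathsf y$. So the average of the truncated waves is $\lesssim_{r_0}K^{-1}+|\mathsf t|^{-1}+\la^{-1}$ in $L^\infty$, and $\lesssim_{r_0}1$ in $L^1$. Its spectrum lies in boundedly many boxes. Hence it is small in $X_3$ for $|\mathsf t|\ge r_1$, if $r_1$ and $K$ are large. So is $\tilde v$, by \eqref{dec}.

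For $|\mathsf t|\le r_1$ we have $\mathsf h(\rho)e^{-\ii\omega_0(t-t_*)}\to1$ as $n\to\infty$. There the sum of the waves is a Riemann sum for the integral above, and it converges in the Schwartz space as $K\to\infty$. Finally $(1-\chi)v_\infty\to0$ on this interval as $r_2\to\infty$.
\end{proof}

\subsection{The nonlinear solution}

\begin{proof}[Proof of Proposition \ref{Pmain}]
Let $u=U+\la^2v$ be the solution of \eqref{main} with $v(t_0)=v_{\rm lin}(t_0)$. Thus
\[
\ii\partial_tv=\Lambda v+Q'(U)v+\la^2Q(v).
\]

{\sc Back to time zero.} Since $\Gamma(t_*-t_0)\gtrsim_K\la^6$, Proposition \ref{Pwave} gives $\|v(t_0)\|_\Xi\le\exp(-c_K\la^6)$. We apply Lemma \ref{Len} backward in time, with $f=Q'(U-U^r)v+\la^2Q(v)$. By Lemmata \ref{LKP} and \ref{Lsys}, $\int_0^{\la^{13}}\mathfrak p\,d\tau\lesssim_K\la^5$. So $v$ exists on $[0,t_0]$ and remains exponentially small. Hence $u_0=u(0)$ is smooth and $\|u_0\|_{H^s}\le\e R\la$.

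\smallskip
{\sc Before the rise.} Let $t_1=t_*-\rho_1/\Gamma$, $t_2=t_*-r_*/\la^2$ and $e=v-v_{\rm lin}-\tilde z$. On $[t_0,t_1]$ we have $\tilde v=\tilde z=0$, and \eqref{cheb} gives $\|v_{\rm lin}\|_{X_3}\lesssim(\log\la)^{-2}e^{0.8\rho}$. As long as $e$ satisfies the same bound,
\[
\|Q(v)\|_{X_{3/2}}\lesssim(\log\la)^{-4}e^{1.6\rho}.
\]
Since $1.6>1.5$, Proposition \ref{Pdisp} yields $\|e\|_{X_3}\lesssim_K(\log\la)^{-3}e^{1.6\rho}$. This closes the bootstrap. By the same estimate, the source on $[t_0,t_1]$ contributes $o(1)$ to $e$ on $[t_1,t_2]$.

\smallskip
{\sc The collision.} On $[t_1,t_2]$ we have
\[
\big(\ii\partial_t-\Lambda-Q'(U)\big)e=\la^2\big(Q(v)-Q(\tilde v+\tilde z)\big)-\la^2\mathsf r ,
\]
where, in the variables $(\mathsf t,\vartheta,\mathsf y)$,
\[
\mathsf r=[\ii\partial_{\mathsf t}-E(D),\chi]z_\infty+(\chi-\chi^2)Q(u_\infty)-\la^{-2}\big(G(\fe,\fe)D_\vartheta^2+2+Q'(U)\big)\tilde z .
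\]
The norms $\|z_\infty\|_{H^{L+3}}$ and $\|Q(u_\infty)\|_{H^{L+2}}$ are integrable in $\mathsf t$. Therefore $\int\|\mathsf r\|_{X_2}d\mathsf t\le\epsilon_0$ when $r_2$ and $n$ are large. The term $\mathsf r$ is supported in $t\geq t_*-1$, where the flow of \eqref{lin} has norm at most $2$ on $X_2$.

Let $\mathsf e(\mathsf t)$ be the supremum of $\epsilon_0+\|e\|_{X_3}$ up to time $\mathsf t$. Since $\rho_1\to0$, Proposition \ref{Pdisp} applies on $[t_1,t_2]$ without the logarithm. Its kernel is then $\lesssim1$, with integral $\lesssim\la^{-2}(1+C_K\rho_1)\lesssim\la^{-2}$. Lemma \ref{Lcoll} and \eqref{dec} give
\[
\mathsf e(\mathsf t)\lesssim\epsilon_0+\int_{-\infty}^{\mathsf t}|\mathsf t'|^{-2}\mathsf e(\mathsf t')\,d\mathsf t'+\mathsf e(\mathsf t)^2 .
\]
The constant is independent of $\epsilon_0$, $r_2$, $K$ and $n$. For small $\epsilon_0$, Gronwall's lemma and continuity give $\mathsf e\lesssim\epsilon_0$. So $u$ exists up to time $t_2$, and
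\[
\|\la^{-2}u-\chi u_\infty\|_{L^\infty}\lesssim\epsilon_0\qquad\text{on }[t_1,t_2].
\]

Take $\psi(\mathsf t,\mathsf y)$ from Proposition \ref{Peucl}, and $r_2$ so large that $\chi=1$ on its support. Both sides of \eqref{crit} scale by the same factor $\la^{2-L}$, and the contribution of the mass disappears as $n\to\infty$. So \eqref{crit} holds for $u$, with $T_1=t_2$, if we choose $\epsilon_0$ small, then $r_2$ and $K$ large, and then $n$ large. The support of $\psi$ lies in $0<t<\la^{P+15}$.
\end{proof}

\subsection{The Baire argument}

\begin{proof}[Proof of Theorem \ref{thm}]
Choose $P$ so large that $(P-C_1-1)(1+\mathtt a)>P+15$, and put $d_0=d_1+50P^2$. For an integer $s\ge d$, let $O_s$ be the set of pairs $(G,m)$ for which some $u_0$ with $\|u_0\|_{H^s}<1/s$ fails before a time $T_2<\|u_0\|_{H^s}^{-1-\mathtt a}$. This set is open. By Lemma \ref{Lcrit} and the openness of \eqref{crit} in $u_0$, every pair in $\bigcap_sO_s$ satisfies the conclusion. It remains to show that, for each $m$, the section of $O_s$ is dense.

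Let $G_*$ be the positive definite form on $\LL\otimes\R$ for which the vectors $\s$, $\hat\s-p_\s-\s$ and $\fe$ are orthonormal, $h$ is the identity, $\gamma_l=1$, and there are no cross terms. It satisfies \eqref{tagcond} with all right sides equal to zero. Hence, for every large $\varrho$, Proposition \ref{Pmain} applies to some form $G_\infty$ at bounded distance from $\varrho^2G_*$.

Let $G_0$ be any metric on $\T^d$. Choose an injective homomorphism $\mathsf M:\LL\to\Z^d$ and an integer $\varrho_0$ such that $\varrho_0^2G_*$, transported by $\mathsf M$, is close to $2G_0/m$. This is possible because rational matrices are dense. For a large integer $l$, take $\varrho=l\varrho_0$ and embed $\LL$ by $l\mathsf M$. For $n$ large, this transports $G_n$ to a metric close to $2G_0/m$.

Lift the solution of Proposition \ref{Pmain} through the dual covering, and rescale it to mass $m$. Norms and times change by factors independent of $n$. By the choice of $P$, for $n$ large we obtain a metric $G$ close to $G_0$ with $(G,m)\in O_s$.
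\end{proof}

\appendix
\section{Non-resonance conditions}\label{app}

In this appendix $\equiv$ denotes an identity in the parameters, for fixed $n$. We use coordinates adapted to a basis of $\mathcal O$. Up to a fixed factor, for $k,k'\in\LL_0$ the quantities $\la^2G(k,k')$ and $\beta(k)$ are affine functions of the parameters other than $\gamma,\cc$. Their coefficients are integers of size $O(\la^2\langle k\rangle\langle k'\rangle)$. The number of these parameters is an absolute constant.

A nonzero integer polynomial of degree at most two is smaller than $\epsilon$ only on a set of measure $O(\epsilon^{1/2})$, locally. By the Borel--Cantelli lemma we obtain the following alternative, for almost all parameters.
\begin{itemize}
\item[(D)] An integer polynomial of degree at most two in the quantities $G(k,k')$ and $\beta(k)$, with bounded coefficients, boundedly many terms and frequencies at most $\la^C$, is either $\equiv0$ or at least $\la^{-C'}$ in modulus.
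\end{itemize}
We take $P$ so large that all quantities $\la^C\delta$ below are smaller than these lower bounds.

\begin{lemma}\label{Ltag}
Suppose that $G(\ft_1,\ft_2)\equiv1$ on $\{\theta=0\}$. If $\ft_1+\ft_2$ is the tag of an active mode, or if both $\ft_1$ and $\ft_2$ are, then $\{\ft_1,\ft_2\}$ is $\{\s',\s''\}$, $\{p_\s,\ell_\s\}$ or $\{\s,\ell_\s^*\}$ for some $\s$.
\end{lemma}
\begin{proof}
The form $G$ is free on the span of $\fe$ and the $\hat\s$. So one of the two tags, say $\ft_1$, lies in $\Z^\Sigma$.

Suppose that $\ft_2\in\Z^\Sigma$ too. On $\Z^\Sigma$ all entries of $G$ are free, except those of pairs of parents, which equal $1$. In particular $\ft_1$ and $\ft_2$ have disjoint supports. Under either hypothesis they therefore have nonnegative coefficients. So they form a pair of parents.

Otherwise $\ft_2\in\hat\s+\Z^\Sigma$ for some $\s$. On $\Z^\Sigma$ the form $G(\hat\s,\cdot)$ is constrained only at $p_\s$ and $\s$. Hence $\ft_1=ap_\s+b\s$, and then $\ft_2=\hat\s-a'p_\s-b'\s$. By \eqref{tagcond},
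\[
G(\ft_1,\ft_2)=a+b+a(1-a')G(p_\s,p_\s)+b(1-b')G(\s,\s)-(ab'+a'b)G(p_\s,\s).
\]
The three products on the right are independent. This forces $(a,b)=(a',b')\in\{(1,0),(0,1)\}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{Lres}]
Let $k=(\ft_1,X_1)$ and $k'=(\ft_2,X_2)$. In $(i)$ and $(ii)$ all frequencies are at most $\la^C$, so by (D) we may assume $G(k,k')\equiv1$. Setting $\theta=0$ and $\varphi_g=0$, we get $G(\ft_1,\ft_2)\equiv1$ and $G(X_1,X_2)\equiv0$. Thus Lemma \ref{Ltag} applies.

Suppose that the block $\iota$ of $X_1+X_2\in\HH^2\times\HH^2$ is $a\vv_i$. Taking for $h$ the real rank one form on this block which vanishes on $\vv_i$, and then the identity on this block, we find:
\begin{equation}\label{block}
\text{the block $\iota$ of $X_1$ is }b\vv_i,\text{ with }\langle b,a\rangle=|b|^2 .
\end{equation}

$(ii)$ The first claim is Lemma \ref{Ltag}. If $k''$ is a cascade port, then $\ft_1$ is a parent of its species, which leaves two possible species. The congruence defining $\LL_0$ gives $b\ne0$ in \eqref{block}. So $k$ determines $i$ and $b$, and \eqref{BS} bounds the number of possible generations.

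$(i)$ Suppose first that $k$ and $k''$ are active. If $k$ is a catalyst, we have a triad. Otherwise \eqref{block} shows that $k$ and $k''$ have the same index $i$, and gives $\re(\pi_\nu^r\alpha)=1$ with $\alpha\in\{1,1\pm J_\nu\}$. Here $2r\in q\Z$ is the discrepancy between their generations and those of a triad. By \eqref{q}, $r=0$.

Suppose next that $k$ and $k'$ are active. If one is a catalyst, we have a triad. Otherwise they are cells of species $\s'$ and $\s''$. For real vectors $\mathbf u,\mathbf u'$ we have $G(a\mathbf u,b\mathbf u')=\re(\bar ba\;\mathbf u^Th\mathbf u')$. If the indices $i$ of the two cells differ, $\mathbf u^Th\mathbf u'$ is an arbitrary quaternion. So the indices agree.

Let the two generations be $\nu$ and $\nu+2r$. For a cascade species $\s$ we get $\re(\pi_\nu^rJ_\nu)=0$. For $\s=w_g$ the imaginary part of $\mathbf u^Th\mathbf u'$ is arbitrary, so $\pi_\nu^r\in\R$. In both cases $r=0$ by \eqref{irr}. For $\s=w_g$ we then have $G(k,k')=1-\theta+2^{\nu-n}\theta$, so $\nu=n$.

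$(iii)$ This is clear outside a fixed finite set. On that set $G_\infty(\jj,\ell-\jj)\not\equiv1$. Indeed this quantity depends on $\gamma$ if $\eta\ne0$, and Lemma \ref{Ltag} applies if $\eta=0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{Lgraph}]
Write $X_j$ for the component in $\mathcal O^4$ of $j\in\LL_0$. We need two facts.

First, no three of the points $X_k$, with $k$ a pump, are collinear. They are rank one tensors $a\otimes\vv$ with $|a|$ and $v_1v_2$ fixed. A line through three rank one tensors lies in some $a\otimes\R^2$ or $\HH\otimes\vv$. There the pumps lie on a hyperbola or on a sphere.

Second, let $k\neq k'$ be pumps of species $w_g,w_{g'}$, and suppose $G(j,k-k')\equiv0$. We claim that
\begin{equation}\label{orth}
\re(\overline{\xi_ng}\,X_j)=0,\qquad\text{and }\ j=0\ \text{ if }g\ne g'.
\end{equation}
If $g'=\pm g$, the first identity follows by varying the real parts of the diagonal blocks of $h$. If $g\ne g'$, the tag $\ft$ of $j$ satisfies $G(\ft,w_g-w_{g'})\equiv0$. All entries of $G(\cdot,w_g)$ on tags are free, except the one at $\hat w_g$, so $\ft=0$. Varying $\varphi_g$ and $\varphi_{g'}$ gives $X_j\in\xi_ng\R^4\cap\xi_ng'\R^4$. This space is zero unless $g'=-g$, and in that case the first identity gives $X_j=0$. The claim follows.

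A vertex $\jj=(j,\eta)$ with an edge has $|\jj|\lesssim_K\la$. If it has two edges, with pumps $k$ and $k'$, then
\begin{equation}\label{two}
|G(j,k-k')+\beta(k-k')F(\eta)|\le2\delta .
\end{equation}
Suppose it has a third edge, with pump $k''$. If the three pumps have the same species $w_g$, then $X_k$ is a combination of $k-k'$ and $k-k''$ with coefficients $\lesssim_K1$. Hence $|G(\jj,w_g-\jj)-1|\lesssim_K\delta$, which contradicts Lemma \ref{Lres}$(iii)$. Otherwise we eliminate $F$ and use (D):
\[
G(j,k-k')\beta(k-k'')\equiv G(j,k-k'')\beta(k-k').
\]
Since $\beta$ is free and the pumps are not collinear, both values of $G$ vanish identically. By \eqref{orth}, $j=0$. Then \eqref{two} and (D) give $|F|\le\la^C\delta$. So $G(\jj,k-\jj)=\beta(k)F-E\le1/2$, a contradiction.

Thus all degrees are at most two. There are no loops, since $w_g\notin2\mathcal T$. Suppose finally that $\jj+\jj'=k$ is an edge, and that $\jj$ and $\jj'$ have further edges with pumps $k'$ and $k''$. As before,
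\[
G(j,k-k')\beta(k-k'')+G(j',k-k'')\beta(k-k')\equiv0 .
\]
If $k'=k''$, this gives $G(k,k-k')\equiv0$. If $k'\ne k''$, both values of $G$ vanish identically. In both cases \eqref{orth} gives $\re(\overline{\xi_ng}\,X_k)=0$, which is false.
\end{proof}

\begin{proof}[Proof of Lemma \ref{Lgood}]
Let $|\mathsf d_i(\eta)|\le\e$. Each resonance excluded in (a) or (b) implies an inequality $|\alpha F+\alpha'|\le2\delta$, where $\alpha,\alpha'$ do not depend on $\eta,\gamma,\cc$. In case (b) we subtract $\mathsf d_i$ to obtain it. There are at most $\la^C$ such inequalities. We check that $\alpha$ and $\alpha'$ never both vanish identically.

In (a), $\alpha=\pm\beta(k)\not\equiv0$ for a pump, while for a catalyst $\alpha'$ contains the free quantity $\pm G(\fe,k)$. In (b), put $\zeta=k_i-2\fe$ and $\zeta'=k-2j'$. Then
\[
\alpha=\beta(\zeta'-\zeta),\qquad4\alpha'=G(k,k)-G(k_i,k_i)-G(\zeta',\zeta')+G(\zeta,\zeta).
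\]
If $\alpha\equiv0$, then $X_{\zeta'}=X_\zeta$. If $\alpha'\equiv0$, the dependence on $G(\fe,\cdot)$ shows that $\zeta$ and $\zeta'$ have the same tag. So if both vanish, then $\zeta=\zeta'$ and $G(k,k)\equiv G(k_i,k_i)$. Varying $G(w_1,w_1)$ and the diagonal blocks of $h$ gives $k=k_i$. Hence $j'=\fe$, which is the permitted case.

By (D), an $\eta$ which is not good has $F(\eta)$ in a fixed set of measure at most $\la^C\delta$. Let $(\gamma,\cc)$ range over a compact set. For $\eta\ne0$, the pair $(E(\eta),F(\eta))$ has a bounded density. Only $|\eta|\lesssim_K\la$ can occur. So the mean number of exceptional $\eta$ is $\lesssim_K\la^{L+C}\delta\e$. We conclude by Markov's inequality and the Borel--Cantelli lemma, since $\la$ grows geometrically with $n$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{Lweyl}]
Let $S_l(r)=\sup_y|\sum_{\eta\in\Z}\chi_0(\eta/\la)e^{\ii\eta y-\ii r\gamma_l\eta^2}|$, where $\chi_0$ is a cut-off equal to one on $[-3,3]$. By Galilean invariance and interpolation with the $L^2$ bound, it suffices to prove
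\[
\la^{-L}\prod_lS_l(r)\lesssim\langle\la^2r\rangle^{-L/2}+\la^{-L/4}.
\]
Weyl differencing gives
\[
S_l(r)^2\lesssim\sum_{|j|\lesssim\la}\la\,\big\langle\la\,{\rm dist}(j\gamma_lr/\pi,\Z)\big\rangle^{-2}.
\]
If $\la|r|$ is small, this is $\lesssim\la^2\langle\la^2r\rangle^{-1}$, as required. Otherwise its integral over $\gamma_l$ in a compact subinterval of $(0,\infty)$ is $\lesssim\sum_j(1+\la\langle\la jr\rangle^{-2})\lesssim\la$. By Fubini's theorem and Markov's inequality, $\prod_l(1+S_l(r))\le\la^{3L/4}$ outside a set of $\gamma$ of measure $\lesssim\la^{-L/2}$. We apply this on a net in $r$ of mesh $\la^{-3}$. It has $\lesssim\la^{3P+3}$ points, and between them $S_l$ varies by $O(1)$. The Borel--Cantelli lemma gives \eqref{disp}.

The last claim is clear for small $|r|$. For each other $r$, the set of $\cc$ with ${\rm dist}(r\cc,2\pi\Z^L)\le2\la^{-1/2}$ has measure $\lesssim\la^{-L/2}$ locally. We conclude with the same net.
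\end{proof}

\end{document}
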